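\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bB}{\mathbb B}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bE}{\mathbb E}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\qand}{\quad\text{and}\quad}

\title[Grothendieck's theorem for multipliers]{Grothendieck's theorem and cotype\\ in algebras of multipliers}
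\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the dual of the multiplier algebra of every complete Pick space has cotype $2$. For regular unitarily invariant complete Pick spaces $\cH$ on the ball, we show that the closure $A(\cH)$ of the polynomials in the multiplier algebra satisfies Grothendieck's inequality. All constants are universal. For the Hardy space on the disc these are theorems of Bourgain, and our results cover the Drury--Arveson space and the Dirichlet space as well. As an application, we obtain a Pick and peak interpolation theorem on products. A non-commutative form of the method shows that the dual of a nest algebra has cotype $2$. In particular, the trace class modulo its triangular part has cotype $2$, which answers a question recorded by Pisier and Xu.
\end{abstract}

\maketitle

\section{Introduction}

Grothendieck's inequality says that every bounded bilinear form $u$ on a space $C(X)$ of continuous functions satisfies
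\[
 |u(a,b)| \le K \|u\| \, \|a\|_{L^2(\mu)} \|b\|_{L^2(\nu)}
\]
for suitable probability measures $\mu$ and $\nu$, where $K$ is a universal constant. A companion fact is that $C(X)^*$ has cotype $2$. Here a Banach space $\cY$ has \emph{cotype $2$} if there is a constant $c$ such that
\begin{equation}\label{eqn:cotype}
 \Big( \sum_{i=1}^n \|y_i\|^2 \Big)^{1/2} \le c \, \bE \Big\| \sum_{i=1}^n \omega_i y_i \Big\|
\end{equation}
for all $y_1,\ldots,y_n \in \cY$, where the $\omega_i$ are independent and uniformly distributed in $\{\pm 1,\pm \sqrt{-1}\}$. The least such $c$ is denoted by $c_2(\cY)$. (Using random signs instead changes it by a factor of at most $2$.) Both results extend to $C^*$-algebras, by work of Tomczak-Jaegermann \cite{TJ74}, Pisier \cite{Pisier78} and Haagerup \cite{Haagerup85}; see \cite{Pisier12} for a survey.

Neither property passes to subspaces. It is a deep theorem of Bourgain \cite{Bourgain84,Bourgain84b} that the disc algebra $A(\bD)$ nevertheless has both. Other proofs were found by Kislyakov \cite{Kislyakov92} and Pisier \cite{Pisier92b}, and an account is given in \cite{GK01}. These proofs use outer functions with prescribed modulus and estimates for conjugate functions, tools that are specific to one variable.

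Several other theorems about $A(\bD)$ and $H^\infty(\bD)$ extend to multiplier algebras of complete Pick spaces. Examples of such spaces are the Hardy space $H^2(\bD)$, the Dirichlet space, and the Drury--Arveson space $H^2_d$ on the unit ball $\bB_d \subset \bC^d$. For instance, the corona theorem holds for the multipliers of $H^2_d$ \cite{CSW11}, and interpolating sequences are characterized in every complete Pick space \cite{AHMR19}. For a regular unitarily invariant space $\cH$ on $\bB_d$, let $A(\cH)$ be the norm closure of the polynomials in the multiplier algebra $\Mult(\cH)$. (Definitions are given in Subsection \ref{ss:Pick}.) Extending work of Clou\^atre and Davidson \cite{CD16}, Davidson and Hartz \cite{DH23} proved that
\[
 A(\cH)^* = \Mult(\cH)_* \oplus_1 \operatorname{TS}(\Mult(\cH)),
\]
where the second summand is a band of measures on the sphere, and they deduced sharp interpolation theorems. For the Drury--Arveson space, Chalmoukis and Hartz \cite{CH24} described this band in terms of a capacity. A band of measures is an $L^1$-space, so its geometry is known. The decomposition does not reveal the geometry of the first summand, which for the disc algebra is $L^1/H^1_0$, the subject of Bourgain's theorem.

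We will extend Bourgain's theorem to complete Pick spaces.

\begin{thm}\label{thm:cotype_intro}
Let $\cH$ be a complete Pick space. Then $\Mult(\cH)^*$ has cotype $2$. If $\cH$ is a regular unitarily invariant space on $\bB_d$, then $A(\cH)^*$ has cotype $2$ as well. The cotype constants are bounded by a universal constant.
\end{thm}

A more precise result, which determines the norms of random sums in these spaces up to a constant, will be proved in Theorem \ref{thm:cotype}.

In general, the multiplier norm is not comparable to the supremum norm, and measures alone cannot control bilinear forms on $A(\cH)$; see Remark \ref{rem:vector}. It turns out that adding a single vector is enough.

\begin{thm}\label{thm:GT_intro}
There is a universal constant $K$ with the following property. Let $\cH$ and $\cK$ be regular unitarily invariant complete Pick spaces on $\bB_d$ and $\bB_{d'}$, and let $u$ be a bounded bilinear form on $A(\cH) \times A(\cK)$. Then there exist $f \in \cH$, $g \in \cK$ and positive measures $\mu$ on $\partial \bB_d$ and $\nu$ on $\partial \bB_{d'}$, with $\|f\|^2 + \|\mu\| \le 1$ and $\|g\|^2 + \|\nu\| \le 1$, such that
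\[
 |u(a,b)| \le K \|u\| \Big( \|af\|_{\cH}^2 + \int |a|^2 \, d\mu \Big)^{1/2} \Big( \|bg\|_{\cK}^2 + \int |b|^2 \, d\nu \Big)^{1/2}
\]
for all $a \in A(\cH)$ and $b \in A(\cK)$.
\end{thm}

In particular, every bounded operator from $A(\cH)$ into $A(\cK)^*$ factors through a Hilbert space. Taking $\cH = \cK = H^2(\bD)$, we recover Bourgain's version of Grothendieck's inequality. To our knowledge, neither theorem was known for the Drury--Arveson space or for the Dirichlet space. The proofs are completed in Section \ref{S:GT}, where we also treat arbitrary complete Pick spaces and operators with values in spaces of cotype $2$.

In Section \ref{S:products}, we combine Theorem \ref{thm:GT_intro} with the Pick and peak interpolation theorem of \cite{DH23}. We find that interpolation by sums $\sum a_i(z) b_i(w)$, with control of $\sum \|a_i\| \|b_i\|$, is governed by Pick matrices up to a universal constant.

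Our method has a non-commutative counterpart. Pisier \cite{Pisier92} showed that much of the interpolation theory behind Bourgain's theorem holds for operator valued Hardy spaces and triangular matrices. The question of whether the non-commutative analogues of $L^1/H^1$ have cotype $2$ was left open, even for the quotient $S_1/T_1$ of the trace class by the strictly upper triangular trace class operators; see \cite[Section 8]{PX03}. For a finite family $a = (a_i)$ of operators, write
\[
 \|a\|_c = \Big\| \sum a_i^* a_i \Big\|^{1/2}, \quad \|a\|_r = \Big\| \sum a_i a_i^* \Big\|^{1/2}, \quad \|a\|_{rc} = \max(\|a\|_r, \|a\|_c).
\]

\begin{thm}\label{thm:nest_intro}
Let $\cA$ be a nest algebra on a separable Hilbert space, or let $\cA = H^\infty(\bD, B(\ell^2))$. Then $\cA^*$ has cotype $2$, and every bounded, separately weak-$*$ continuous bilinear form $u$ on $\cA \times \cA$ satisfies
\[
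 \Big| \sum u(a_i,b_i) \Big| \le K \|u\| \, \|a\|_{rc} \|b\|_{rc}
\]
with a universal constant $K$. In particular, the spaces $S_1/T_1$ and $L^1(\bT,S_1)/H^1_0(\bT,S_1)$ have cotype $2$.
\end{thm}

This will be proved in Section \ref{S:nest}.

All three theorems follow from a truncation property: a random sum $\sum \omega_i a_i$ can be approximated in mean square by a uniformly bounded random element \emph{of the same algebra}. In a $C^*$-algebra, this is achieved by functional calculus, and the passage from truncation to cotype and to Grothendieck's inequality is well known \cite{Pisier78,HM07}. The difficulty is to truncate without leaving the algebra. Following Bourgain's plan, we do so with the help of an analytic partition of unity that is adapted to a given weight. We construct it from extremal functions and a fixed point, and no conjugate functions appear. Fixed point theorems were used to produce regular weights in one variable by Kislyakov \cite{Kislyakov03}. We also rely on the Sarason function, as developed by Aleman, Hartz, M\textsuperscript{c}Carthy and Richter \cite{AHMR18}, and on Hartz's column--row theorem \cite{Hartz23}. The Pick property is used throughout, so our results do not apply to the ball algebra $A(\bB_d)$ for $d \ge 2$.

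\section{Preliminaries}

Throughout, $C$ denotes a universal constant that may change from line to line, and $x \lesssim y$ means $x \le Cy$.

\subsection{Complete Pick spaces}\label{ss:Pick}

We refer to \cite{AM02} for background. By a \emph{complete Pick space}, we mean a reproducing kernel Hilbert space $\cH$ on a set $X$ whose kernel has the form
\[
 k(z,w) = \frac{1}{1 - \langle \theta(z), \theta(w) \rangle},
\]
where $\theta$ is an injective map from $X$ into the open unit ball of a Hilbert space and $\theta(z_0) = 0$ for some $z_0 \in X$. We write $k_w = k(\cdot,w)$, so that $k_{z_0} = 1$. If $z_0 \in Y \subset X$, then $\cH|_Y$ is again a complete Pick space, and every multiplier of $\cH|_Y$ extends to a multiplier of $\cH$ of the same norm. The norm of a scalar or matrix valued multiplier is the supremum of the norms of its restrictions to finite sets.

We identify a multiplier $a$ with the operator $M_a$. The following result is Hartz's column--row theorem \cite{Hartz23}.

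\begin{thm}\label{thm:column_row}
If $a = (a_i)$ is a finite family of scalar multipliers of a complete Pick space, then $\|a\|_r \le \|a\|_c$.
\end{thm}

A space $\cH$ on $\bB_d$, where $d < \infty$, is \emph{regular unitarily invariant} if its kernel is $\sum_{n \ge 0} c_n \langle z,w \rangle^n$ with $c_0 = 1$, $c_n > 0$ and $c_n/c_{n+1} \to 1$. We need two facts about these spaces, both of which can be found in \cite[Section 2]{DH23}. First, the Fej\'er means $\sigma_N$ are completely contractive finite rank maps from $\Mult(\cH)$ into the polynomials. They converge to the identity pointwise in the weak-$*$ topology on $\Mult(\cH)$, and pointwise in norm on $A(\cH)$. Second, there is an exact sequence
\begin{equation}\label{eqn:exact}
 0 \to K(\cH) \to C^*(A(\cH)) \to C(\partial \bB_d) \to 0,
\end{equation}
where $K(\cH)$ denotes the compact operators and $M_a$ is sent to $a|_{\partial \bB_d}$.

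\subsection{Random sums}

Let $\Omega_n = \{\pm 1, \pm \sqrt{-1}\}^n$, equipped with the uniform probability measure. For a Hilbert space $\cL$ and a function $F: \Omega_n \to B(\cL)$, set
\[
 \|F\|_\infty = \max_\omega \|F(\omega)\|, \quad \|F\|_c = \|\bE F^* F\|^{1/2}, \quad \|F\|_r = \|\bE F F^*\|^{1/2},
\]
and $\|F\|_{rc} = \max(\|F\|_r, \|F\|_c)$. These last three are the corresponding norms of the finite family $(|\Omega_n|^{-1/2} F(\omega))_\omega$. For $a = (a_1,\ldots,a_n)$, let
\[
 S_a(\omega) = \sum_{i=1}^n \omega_i a_i.
\]
Then $\|S_a\|_{rc} = \|a\|_{rc}$. Bessel's inequality shows that
\begin{equation}\label{eqn:Bessel}
 \| (\bE \, \ol{\omega_i} F)_{i=1}^n \|_{rc} \le \|F\|_{rc} \le \|F\|_\infty.
\end{equation}
The functions $1$ and $\ol{\omega_i} \omega_j$ for $i \ne j$ are orthonormal, and therefore
\begin{equation}\label{eqn:fourth}
 \bE (S_a^* S_a)^2 = \Big( \sum_i a_i^* a_i \Big)^2 + \sum_{i \ne j} a_j^* a_i a_i^* a_j \le 2 \|a\|_{rc}^2 \sum_i a_i^* a_i.
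\end{equation}

\begin{defn}
A subspace $\cA \subset B(\cL)$ has the \emph{truncation property} with constant $C_0$ if, whenever $a_1,\ldots,a_n \in \cA$ satisfy $\|a\|_{rc} \le 1$ and $\lambda > 0$, there exists $F: \Omega_n \to \cA$ with
\[
 \|F\|_\infty \le \lambda \qand \|S_a - F\|_{rc} \le C_0/\lambda.
\]
\end{defn}

\section{Cut-off functions}\label{S:cutoff}

In this section and the next, $\cH$ is a complete Pick space on a \emph{finite} set $X$. Then every function on $X$ belongs to $\cH$ and is a multiplier. If $\cE$ is a finite dimensional Hilbert space, then each $h \in \cH \otimes \cE$ defines a multiplication operator $M_h: \cH \to \cH \otimes \cE$. We write $\|h\|$ for the Hilbert space norm of $h$ and $\|h\|_{\Mult}$ for the norm of $M_h$.

The \emph{Sarason function} of $h$ is
\[
 V_h = 2 M_h^* h - \|h\|^2 \in \cH.
\]
The following inequality is from \cite{AHMR18}. We include the short proof.

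\begin{lem}\label{lem:Sarason}
If $h \in \cH \otimes \cE$ and $g \in \cH$, then $\|hg\|^2 \le \Re \langle V_h g, g \rangle$.
\end{lem}

\begin{proof}
Let $v = M_h^* h$ and $h_w = h k_w$, so that $v(z) = \langle h, h_z \rangle$. Let $\theta_i$ be the coordinates of $\theta$. The form of the kernel shows that the row $(M_{\theta_i})_i$ is a contraction and that $h_w - h = \sum_i \theta_i \ol{\theta_i(w)} h_w$. Hence
\[
 \langle h_w - h, h_z - h \rangle \preceq \langle \theta(z), \theta(w) \rangle \langle h_w, h_z \rangle,
\]
where $\preceq$ is the order of positive semidefinite kernels. Expanding the left-hand side, we obtain
\[
 \frac{\langle h_w, h_z \rangle}{k(z,w)} \preceq v(z) + \ol{v(w)} - \|h\|^2 = \tfrac12 \big( V_h(z) + \ol{V_h(w)} \big).
\]
By the Schur product theorem, we may multiply by $k(z,w)$. The result is the operator inequality $M_h^* M_h \le \Re M_{V_h}$.
\end{proof}

Our first consequence truncates a single function, with an error that is measured in $\cH$.

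\begin{lem}\label{lem:truncate_one}
Let $f \in \cH$ and $\lambda > 0$. There exists $G \in \cH$ with $\|G\|_{\Mult} \le \lambda$ and $\|f - G\| \le \lambda^{-1} \|M_f^* f\|$.
\end{lem}

\begin{proof}
Let $V = V_f$. Since $\Re M_V \ge 0$, the multiplier $1 + \lambda^{-2} V$ is invertible. Set $G = f/(1 + \lambda^{-2} V)$. If $g = (1 + \lambda^{-2} V) g'$, then
\[
 \|G g\|^2 = \|f g'\|^2 \le \Re \langle V g', g' \rangle \le \tfrac14 \lambda^2 \|g' + \lambda^{-2} V g'\|^2 = \tfrac14 \lambda^2 \|g\|^2.
\]
Thus $\|G\|_{\Mult} \le \lambda/2$. The component of $M_f^* f$ along the constants is $\|f\|^2$, so $\|V\| \le 2 \|M_f^* f\|$. It remains to note that $f - G = \lambda^{-2} G V$.
\end{proof}

Next, we construct multipliers that play the role of the indicator functions of the sets $\{|h| \le 2^j\}$. Part (a) below is an instance of the known fact that extremal functions are contractive multipliers \cite{MT00,AHMR18}. The point of the lemma is the estimate in part (b).

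\begin{lem}\label{lem:cutoff}
For $h \in \cH \otimes \cE$, there exist functions $\psi_j \in \cH$, $j \ge 0$, each depending continuously on $h$, such that
\begin{enumerate}[label=\normalfont{(\alph*)}]
 \item $\|\psi_j g\|^2 + 4^{-j} \|h \psi_j g\|^2 \le \|g\|^2$ for all $g \in \cH$, and
 \item $\sum_{j \ge 0} 4^j \|1 - \psi_j\|^2 \le \frac43 \|h\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
For $j \in \bZ$, let $p_j$ be the unique solution of the extremal problem
\[
 m_j = \min \{ \|p\|^2 + 4^{-j} \|h p\|^2 : p \in \cH, \ p(z_0) = 1 \},
\]
and set $\psi_j = m_j^{-1/2} p_j$. This function depends continuously on $h$. Note that $1 \le m_j \le 1 + 4^{-j} \|h\|^2$.

(a) The vector $\Phi = (\psi_j, 2^{-j} h \psi_j) \in \cH \otimes (\bC \oplus \cE)$ has norm $1$. By minimality, it is orthogonal to $\varphi \Phi$ whenever $\varphi(z_0) = 0$. Hence $M_\Phi^* \Phi = 1$ and $V_\Phi = 1$, so (a) follows from Lemma \ref{lem:Sarason}.

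(b) Let $L_j = \log m_j$ and $\delta_j = 4^{-j} \|h \psi_j\|^2$. Since $\|\psi_j\|^2 = 1 - \delta_j$ and $\psi_j(z_0) = m_j^{-1/2}$,
\[
 \|1 - \psi_j\|^2 = 2 (1 - m_j^{-1/2}) - \delta_j \le L_j - \delta_j.
\]
Using $p_j$ as a competitor for $m_{j-1}$, we find that $m_{j-1} \le m_j (1 + 3 \delta_j)$, whence $L_{j-1} - L_j \le 3 \delta_j$. Therefore
\[
 4^j \|1 - \psi_j\|^2 \le \tfrac43 \big( 4^j L_j - 4^{j-1} L_{j-1} \big).
\]
The right-hand side telescopes, and $0 \le 4^j L_j \le \|h\|^2$ for all $j$.
\end{proof}

\section{Partitions of unity}

The following result is our substitute for Bourgain's decomposition lemma. One should think of $\alpha_\iota$, $\beta_\iota$ and $\gamma_\iota$ as being concentrated where a majorant of $|h_0|$ has size $t_\iota$.

\begin{prop}\label{prop:partition}
Let $\cH$ be a complete Pick space on a finite set, and let $h_0 \in \cH \otimes \cE$ be a unit vector. There exist a finite set $I$, numbers $t_\iota > 0$ and functions $\alpha_\iota, \beta_\iota, \gamma_\iota \in \cH$ for $\iota \in I$ such that
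\begin{enumerate}[label=\normalfont{(\arabic*)}]
 \item $\sum_\iota \alpha_\iota \beta_\iota \gamma_\iota = 1$,
 \item $\|\alpha\|_c \le C$, $\|\gamma\|_c \le C$ and $\|\beta_\iota\|_{\Mult} \le 2$,
 \item $\|\gamma_\iota h_0\|_{\Mult} \le 2 t_\iota$, and
 \item $\sum_\iota t_\iota^2 \|\beta_\iota\|^2 \le C$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\cH$ is finite dimensional, there is an $N \ge 0$ such that every vector valued $h$ with $\|h\|^2 \le 2$ satisfies $\|h\|_{\Mult} \le 2^{N+1}$. The constants below do not depend on $N$.

We first enlarge $h_0$ so that it dominates the errors of its own cut-off functions. For $y = (y_0,\ldots,y_N)$ in the closed unit ball of $\cH \otimes \bC^{N+1}$, let $h = (h_0,y)$, and let $\psi_j$ be the functions associated with $h$ by Lemma \ref{lem:cutoff}. The map
\[
 y \mapsto \big( 2^{j-1} (1 - \psi_j) \big)_{j=0}^N
\]
is continuous. By part (b) of the lemma, the square of the norm of the image is at most $\frac14 \cdot \frac43 \cdot 2 < 1$. Brouwer's theorem therefore yields a fixed point. From now on, $y$ is this fixed point, so that
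\begin{equation}\label{eqn:fixed}
 1 - \psi_j = 2^{1-j} y_j \qquad (0 \le j \le N).
\end{equation}

Define contractive multipliers
\[
 \Psi_{-1} = 0, \qquad \Psi_j = \psi_j \psi_{j+1} \cdots \psi_N \quad (0 \le j \le N), \qquad \Psi_{N+1} = 1.
\]
Part (a) of Lemma \ref{lem:cutoff} gives $4^{-j} \|h \Psi_j g\|^2 \le \|\Psi_{j+1} g\|^2 - \|\Psi_j g\|^2$ for $0 \le j \le N$. Summing over $j$, and using the choice of $N$ for the last term, we obtain
\begin{equation}\label{eqn:square_function}
 \sum_{j=0}^{N+1} 4^{-j} \|h \Psi_j g\|^2 \le 2 \|g\|^2 \qquad (g \in \cH).
\end{equation}
Moreover, each single term is at most $\|g\|^2$.

Let $I = \{0,\ldots,N+1\} \times \{0, \frac12, 1\}$, and let $w_0 = w_1 = \frac16$ and $w_{1/2} = \frac23$ be the weights of Simpson's rule. For $\iota = (j,s) \in I$, set $x_\iota = (1-s) \Psi_{j-1} + s \Psi_j$ and
\[
 t_\iota = 2^j, \quad \alpha_\iota = 12 w_s (\Psi_j - \Psi_{j-1}), \quad \beta_\iota = 1 - x_\iota, \quad \gamma_\iota = x_\iota (1 - x_\iota).
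\]

Let $p$ be the polynomial with $p(0) = 0$ and $p'(x) = 12 x (1-x)^2$. Simpson's rule is exact for cubics, so the sum of $\alpha_\iota \beta_\iota \gamma_\iota$ over $s$, for fixed $j$, equals $p(\Psi_j) - p(\Psi_{j-1})$. Since $p(1) = 1$, this proves (1).

Each $x_\iota$ is the product of $\Psi_j$ and a contractive multiplier. Hence $\|\beta_\iota\|_{\Mult} \le 2$ and $\|\gamma_\iota h_0 g\| \le 2 \|h \Psi_j g\| \le 2^{j+1} \|g\|$, which is (3).

The three indices with $j = 0$ contribute a bounded amount to (2) and (4), so let $j \ge 1$. From the identity $1 - \Psi_j = \sum_{l=j}^N (1 - \psi_l) \Psi_{l+1}$, the same identity for $j-1$, and \eqref{eqn:fixed}, we get
\begin{equation}\label{eqn:tail}
 \|(1 - x_\iota) g\| \le \sum_{l=j-1}^N 2^{1-l} \|y_l g\| \le 2^{3-j} \|h g\| \qquad (g \in \cH).
\end{equation}
Taking $g = 1$ in the first inequality gives $t_\iota \|\beta_\iota\| \le \sum_{l \ge j-1} 2^{j+1-l} \|y_l\|$. As $\sum_l \|y_l\|^2 \le 1$, Young's convolution inequality yields (4). Replacing $g$ with $x_\iota g$ in \eqref{eqn:tail}, we see that
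\[
 \|\gamma_\iota g\| \le 2^{3-j} \|h \Psi_j g\|.
\]
Finally, $\Psi_j - \Psi_{j-1} = 2^{2-j} y_{j-1} \Psi_j$ by \eqref{eqn:fixed}, so $\|\alpha_\iota g\| \lesssim 2^{-j} \|h \Psi_j g\|$. The column estimates in (2) now follow from \eqref{eqn:square_function}.
\end{proof}

\section{Truncation of multipliers}

We are now ready for the main step.

\begin{thm}\label{thm:truncation}
Let $\cH$ be a complete Pick space. Then $\Mult(\cH)$ has the truncation property with a universal constant. If $\cH$ is a regular unitarily invariant space on $\bB_d$, then so does $A(\cH)$.
\end{thm}

\begin{proof}
Let $a_1,\ldots,a_n$ be multipliers with $\|a\|_{rc} \le 1$, and let $\lambda > 0$. By Theorem \ref{thm:column_row}, and after rescaling $\lambda$, it suffices to find $F$ with $\|F\|_\infty \lesssim \lambda$ and $\|S_a - F\|_c \lesssim 1/\lambda$.

Suppose first that $X$ is finite. Fix a unit vector $h_0 \in \cH \otimes \cE$, and let $\alpha,\beta,\gamma$ and $t$ be as in Proposition \ref{prop:partition}. Put $f_\iota = \beta_\iota S_a$. This is the random sum formed from the family $(\beta_\iota a_i)_i$, whose $rc$-norm is at most $2$. Applying \eqref{eqn:fourth} to this family and testing on the vector $1$, we obtain
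\[
 \bE \|M_{f_\iota}^* f_\iota\|^2 \le 8 \sum_i \|a_i \beta_\iota\|^2 \le 8 \|\beta_\iota\|^2.
\]
Lemma \ref{lem:truncate_one}, applied for each $\omega$, gives $G_\iota: \Omega_n \to \Mult(\cH)$ with
\[
 \|G_\iota\|_\infty \le \lambda \qand \bE \|f_\iota - G_\iota\|^2 \le 8 \lambda^{-2} \|\beta_\iota\|^2.
\]
Define $F = \sum_\iota \alpha_\iota G_\iota \gamma_\iota$. This is the product of a row, a diagonal matrix and a column, so Theorem \ref{thm:column_row} shows that
\[
 \|F\|_\infty \le \|\alpha\|_r \, \lambda \, \|\gamma\|_c \le C_1 \lambda
\]
for a universal constant $C_1$. By part (1) of Proposition \ref{prop:partition},
\[
 (S_a - F) h_0 = \sum_\iota \alpha_\iota \, (\gamma_\iota h_0) (f_\iota - G_\iota).
\]
Using the bound for the row $\alpha$, and then parts (3) and (4), we conclude that
\begin{equation}\label{eqn:one_vector}
 \bE \|(S_a - F) h_0\|^2 \lesssim \sum_\iota t_\iota^2 \, \bE \|f_\iota - G_\iota\|^2 \lesssim \lambda^{-2}.
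\end{equation}

We now remove the dependence on $h_0$. Every state $\varphi$ on $B(\cH)$ has the form $\varphi(T) = \langle (T \otimes 1) h_0, h_0 \rangle$ for a unit vector $h_0 \in \cH \otimes \cE$. The function
\[
 (F,\varphi) \mapsto \varphi \big( \bE (S_a - F)^* (S_a - F) \big)
\]
is continuous, convex in $F$ and affine in $\varphi$. Both the state space and the set of all $F$ with $\|F\|_\infty \le C_1 \lambda$ are compact and convex. By the minimax theorem and \eqref{eqn:one_vector}, there is a single $F$ in this set with $\|S_a - F\|_c \lesssim 1/\lambda$.

Now let $X$ be arbitrary. For each finite set $Y \subset X$ containing $z_0$, apply the above to $\cH|_Y$, and extend the values of the resulting function to multipliers of $\cH$ of the same norm. This gives a net $(F_Y)$, which has a cluster point $F$ in the topology of pointwise convergence on $\Omega_n \times X$. Both norm estimates hold for $F$ on every finite subset of $X$, and hence on $X$.

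Finally, if each $a_i$ belongs to $A(\cH)$, then
\[
 S_a - \sigma_N F = \sigma_N (S_a - F) + (S_a - \sigma_N S_a),
\]
and the last term tends to zero in norm. So we may replace $F$ with $\sigma_N F$ for large $N$.
\end{proof}

\section{Cotype and Grothendieck's inequality}\label{S:GT}

The deductions in this section follow the pattern that is familiar from $C^*$-algebras. We state them for spaces with the truncation property, as they will be needed again in Section \ref{S:nest}. For $\varphi_1,\ldots,\varphi_n \in \cA^*$, let
\[
 \|(\varphi_i)\|_{rc}^* = \sup \Big\{ \Big| \sum \varphi_i(a_i) \Big| : a_i \in \cA, \ \|a\|_{rc} \le 1 \Big\}.
\]

\begin{thm}\label{thm:cotype}
Suppose that $\cA$ has the truncation property with constant $C_0$. Then for all $\varphi_1,\ldots,\varphi_n \in \cA^*$,
\[
 \bE \Big\| \sum \omega_i \varphi_i \Big\| \le \|(\varphi_i)\|_{rc}^* \le 4 C_0 \, \bE \Big\| \sum \omega_i \varphi_i \Big\|.
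\]
In particular, $c_2(\cA^*) \le 4 C_0$.
\end{thm}

\begin{proof}
Let $\Phi = \sum \ol{\omega_i} \varphi_i$, which has the same distribution as $\sum \omega_i \varphi_i$. For $F: \Omega_n \to \cA$, \eqref{eqn:Bessel} gives
\[
 |\bE \, \Phi(F)| = \Big| \sum \varphi_i (\bE \, \ol{\omega_i} F) \Big| \le \|(\varphi_i)\|_{rc}^* \|F\|_{rc}.
\]
Taking the supremum over $\|F\|_\infty \le 1$ proves the first inequality. For the second, let $\|a\|_{rc} \le 1$ and truncate $S_a$ at height $\lambda = 2 C_0$. Then
\[
 \Big| \sum \varphi_i(a_i) \Big| = |\bE \, \Phi(F) + \bE \, \Phi(S_a - F)| \le 2 C_0 \, \bE \|\Phi\| + \tfrac12 \|(\varphi_i)\|_{rc}^*,
\]
and we take the supremum over $a$. The last assertion holds because $\|a\|_{rc}^2 \le \sum \|a_i\|^2$, which implies that $(\sum \|\varphi_i\|^2)^{1/2} \le \|(\varphi_i)\|_{rc}^*$.
\end{proof}

Theorem \ref{thm:cotype_intro} is immediate from Theorems \ref{thm:truncation} and \ref{thm:cotype}.

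We call a bounded operator $T$ \emph{approximable} if it is a pointwise limit of finite rank operators of norm at most $\|T\|$, and we use the same term for bilinear forms. The Fej\'er means show that all bounded operators and bilinear forms on $A(\cH)$ are approximable. Operators with values in a Hilbert space are always approximable.

\begin{thm}\label{thm:GT}
Suppose that $\cA$ and $\cB$ have the truncation property with constant $C_0$. Let $a_1,\ldots,a_n \in \cA$ and $b_1,\ldots,b_n \in \cB$.
\begin{enumerate}[label=\normalfont{(\alph*)}]
 \item If $u$ is an approximable bilinear form on $\cA \times \cB$, then
 \[
  \Big| \sum u(a_i,b_i) \Big| \le 37 C_0^2 \|u\| \, \|a\|_{rc} \|b\|_{rc}.
 \]
 \item If $\cY$ has cotype $2$ and $T: \cA \to \cY$ is approximable, then
 \[
  \Big( \sum \|T a_i\|^2 \Big)^{1/2} \le 4 C_0 \, c_2(\cY)^2 \|T\| \, \|a\|_{rc}.
 \]
\end{enumerate}
\end{thm}

\begin{proof}
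We may assume that $u$ and $T$ have finite rank. Every $\varphi \in \cA^*$ satisfies $\sum |\varphi(a_i)|^2 \le \|\varphi\|^2 \|a\|_c^2$. Hence the suprema $\kappa$ and $\pi$ of the left-hand sides in (a) and (b), taken over all $n$ and all families of $rc$-norm at most $1$, are finite. Let $a$ and $b$ be such families.

(a) Let $S = S_a$ and $S'(\omega) = S_b(\ol{\omega})$. Let $F$ and $F'$ be truncations of $S$ and $S'$ at height $4 C_0$. Then $\|S - F\|_{rc}$ and $\|S' - F'\|_{rc}$ are at most $\frac14$, and $\|F\|_{rc} \le \frac54$. We have
\[
 \sum u(a_i,b_i) = \bE \, u(F,F') + \bE \, u(S - F, S') + \bE \, u(F, S' - F').
\]
Thus $\kappa \le 16 C_0^2 \|u\| + \frac14 \kappa + \frac{5}{16} \kappa$, which proves (a).

(b) Let $c = c_2(\cY)$, and let $F$ be a truncation of $S_a$ at height $2 C_0 c$. By \eqref{eqn:cotype},
\[
 \Big( \sum \|T a_i\|^2 \Big)^{1/2} \le c \, \bE \|T F\| + c \big( \bE \|T (S_a - F)\|^2 \big)^{1/2} \le 2 C_0 c^2 \|T\| + \tfrac12 \pi.
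\]
Taking the supremum over $a$ proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GT_intro}]
Assume that $\|u\| = 1$. By Theorems \ref{thm:column_row}, \ref{thm:truncation} and \ref{thm:GT}, there is a universal $K$ such that
\begin{equation}\label{eqn:GT_column}
 \sum |u(a_i,b_i)| \le K \|a\|_c \|b\|_c \le \tfrac{K}{2} \big( \|a\|_c^2 + \|b\|_c^2 \big).
\end{equation}
Consider the continuous affine functions
\[
 (\varphi,\psi) \mapsto \sum_i \Big( \tfrac{K}{2} \big( \varphi(a_i^* a_i) + \psi(b_i^* b_i) \big) - |u(a_i,b_i)| \Big)
\]
on the product of the state spaces of $C^*(A(\cH))$ and $C^*(A(\cK))$. They form a convex cone, and each has a non-negative maximum. By the minimax theorem, they are all non-negative at some point $(\varphi,\psi)$. Replacing $(a,b)$ with $(ta, b/t)$ and optimizing over $t > 0$, we get
\[
 |u(a,b)| \le K \varphi(a^* a)^{1/2} \psi(b^* b)^{1/2}.
\]

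By \eqref{eqn:exact}, the state $\varphi$ is the sum of a positive trace class functional and a positive measure $\mu$ on $\partial \bB_d$. Thus there are $f_m \in \cH$ with $\sum \|f_m\|^2 + \|\mu\| = 1$ and
\[
 \varphi(a^* a) = \sum_m \|a f_m\|^2 + \int |a|^2 \, d\mu \qquad (a \in A(\cH)).
\]
A theorem of Jury and Martin \cite[Theorem 1.1]{JM19} provides $f \in \cH$ with $\|f\|^2 \le \sum \|f_m\|^2$ and a contractive column of multipliers $(q_m)$ such that $f_m = q_m f$ for all $m$. Hence $\sum \|a f_m\|^2 \le \|a f\|^2$. The state $\psi$ is treated in the same way.
\end{proof}

\begin{rem}\label{rem:vector}
The vectors $f$ and $g$ cannot be omitted. Let $\cH = \cK = H^2_d$ with $d \ge 2$, and let $b^\sharp(z) = \ol{b(\ol{z})}$. The form $u(a,b) = \langle a, b^\sharp \rangle$ has norm $1$ and satisfies $u(a,a^\sharp) = \|a\|_{\cH}^2$. Domination by measures alone would bound the norm of $H^2_d$ by a multiple of the supremum norm. This fails for the monomials $(z_1 z_2)^n$.
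\end{rem}

\begin{rem}
If $\cH$ is regular and unitarily invariant, then every bounded, separately weak-$*$ continuous bilinear form on $\Mult(\cH)$ is approximable, again by the Fej\'er means. We have not proved the inequality of Theorem \ref{thm:GT}(a) for non-approximable forms on $\Mult(\cH)$. Theorem \ref{thm:cotype} needs no approximation hypothesis.
\end{rem}

\section{Pick and peak interpolation on products}\label{S:products}

Let $\cH$ be a regular unitarily invariant complete Pick space on $\bB_d$ with kernel $k$. Let $Z = \Lambda \cup E$, where $\Lambda \subset \bB_d$ is finite and $E \subset \partial \bB_d$ is compact and $\Mult(\cH)$-totally null in the sense of \cite{DH23}. We say that a continuous function $\alpha: Z \to \bC^n$, whose values we regard as columns, is \emph{admissible} if $\|\alpha(z)\| \le 1$ for $z \in E$ and
\[
 \big[ k(z,w) (I_n - \alpha(z) \alpha(w)^*) \big]_{z,w \in \Lambda} \ge 0.
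\]
Davidson and Hartz \cite[Corollary 6.3]{DH23} proved that for each $\varepsilon > 0$, an admissible function is the restriction of a column over $A(\cH)$ of norm at most $1 + \varepsilon$. Let $Z'$ be a set of the same kind for a second such space $\cK$.

\begin{thm}\label{thm:product}
There is a universal constant $K'$ such that the following hold for every function $W: Z \times Z' \to \bC$.
\begin{enumerate}[label=\normalfont{(\alph*)}]
 \item If $W(z,w) = \alpha(z)^T \beta(w)$ for admissible functions $\alpha$ on $Z$ and $\beta$ on $Z'$, then there are finitely many $a_i \in A(\cH)$ and $b_i \in A(\cK)$ with
 \[
  W(z,w) = \sum a_i(z) b_i(w) \qand \sum \|a_i\|_{\Mult(\cH)} \|b_i\|_{\Mult(\cK)} \le K'.
 \]
 \item If $W$ has such a representation with $1$ in place of $K'$, then $W(z,w) = \alpha(z)^T \beta(w)$ for admissible functions $\alpha$ and $\beta$.
\end{enumerate}
\end{thm}

\begin{proof}
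(a) Extend $\alpha$ and $\beta$ to columns over $A(\cH)$ and $A(\cK)$ of norm at most $2$. The dual of the projective tensor product of these algebras is the space of bounded bilinear forms. By \eqref{eqn:GT_column}, the tensor $\sum \alpha_i \otimes \beta_i$ has projective norm at most $4K$. So we may take $K' = 5K$.

(b) After rescaling, we may assume that $\|a_i\| = \|b_i\|$ for all $i$. Then the columns $(a_i)$ and $(b_i)$ are contractive multipliers, so their restrictions are admissible.
\end{proof}

\section{Nest algebras}\label{S:nest}

In this section, we prove Theorem \ref{thm:nest_intro}. The main work takes place in $M_n$, with standard basis $e_1,\ldots,e_n$ and Hilbert--Schmidt norm $\|\cdot\|_2$. With respect to a suitably ordered basis, a nest algebra in $M_n$ is an algebra of block upper triangular matrices. Thus it has the form
\[
 \cA = \{ X \in M_n : X_{km} = 0 \text{ whenever } k > f(m) \}
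\]
for a non-decreasing function $f$ with $f(m) \ge m$. For $Y \in M_n$, let $Y^\flat$ be the matrix obtained by keeping the entries with $k > f(m)$ and replacing the others with zero.

We now have to control errors from both sides at once. We first do this for diagonal weights. Then we use a partition of unity to reduce a general weight to a diagonal one.

\subsection{Diagonal weights}

The following lemma is a variant of the simultaneous operator norm and Hilbert--Schmidt norm estimates for triangular completions in \cite{KLW92,FF92}. It is important that the same completion works for rows and for columns.

\begin{lem}\label{lem:completion}
Let $Y \in M_n$ with $\|Y\| \le \frac12$. There exists $Z \in Y + \cA$ with $\|Z\| \le 1$ such that for all $m$,
\[
 \|Z e_m\| \le 2 \|Y^\flat e_m\| \qand \|Z^* e_m\| \le 2 \|(Y^\flat)^* e_m\|.
\]
\end{lem}

\begin{proof}
Let $Z$ maximize $\det(1 - Z^* Z)$ among all contractions in $Y + \cA$. The maximum is positive, so $\|Z\| < 1$. Differentiating in the directions of $\cA$, we see that $N = Z (1 - Z^* Z)^{-1}$ is orthogonal to $\cA$ in the Hilbert--Schmidt inner product, that is, $N = N^\flat$.

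Fix $m$. Let $P$ and $Q$ be the orthogonal projections onto the spans of $\{e_k : k \le m\}$ and $\{e_k : k > f(m)\}$, respectively. Then $\Gamma = Q Z P = Q Y P$ has norm at most $\frac12$, and $\Gamma e_m = Y^\flat e_m$. Since $1 - Z^* Z$ is positive definite, there is a vector $x = e_m + x'$, with $x'$ in the span of $e_1,\ldots,e_{m-1}$, such that $\xi = (1 - Z^* Z) x$ is orthogonal to this span. Then $Z x = N \xi$ lies in the range of $Q$, so $Z x = \Gamma x$. From $\langle \xi, x' \rangle = 0$, we obtain
\[
 \|x'\|^2 = \langle Z x, Z x' \rangle = \langle \Gamma x, \Gamma x' \rangle \le \big( \|\Gamma e_m\| + \tfrac12 \|x'\| \big) \cdot \tfrac12 \|x'\|.
\]
Hence $\|x'\| \le \frac23 \|\Gamma e_m\|$, and
\[
 \|Z e_m\| \le \|\Gamma x\| + \|x'\| \le \|\Gamma e_m\| + \tfrac32 \|x'\| \le 2 \|\Gamma e_m\|.
\]
The matrix $Z^*$ maximizes the same determinant over $Y^* + \cA^*$, where $\cA^*$ here denotes the set of adjoints. This is a nest algebra for the reversed order of the basis, so the second inequality follows from the same argument.
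\end{proof}

\begin{lem}\label{lem:diagonal}
Let $X \in \cA$ and $\lambda > 0$. There exists $G \in \cA$ with $\|G\| \le 3 \lambda$ such that for every diagonal matrix $\Delta$,
\[
 \|(X - G) \Delta\|_2 \le \frac{3}{\lambda} \|X^* X \Delta\|_2 \qand \|\Delta (X - G)\|_2 \le \frac{3}{\lambda} \|\Delta X X^*\|_2.
\]
\end{lem}

\begin{proof}
Let $X = U |X|$ be the polar decomposition, and set $Y = U \min(|X|,\lambda)$ and $R = X - Y$. Then $R^* R \le \lambda^{-2} (X^* X)^2$ and $R R^* \le \lambda^{-2} (X X^*)^2$. Moreover, $Y^\flat = -R^\flat$. Lemma \ref{lem:completion}, applied to $Y/(2\lambda)$, yields $Z \in Y + \cA$ with $\|Z\| \le 2 \lambda$, $\|Z e_m\| \le 2 \|R e_m\|$ and $\|Z^* e_m\| \le 2 \|R^* e_m\|$ for all $m$. Set $G = Y - Z$. Since $X - G = R + Z$, the two estimates hold column by column and row by row, respectively.
\end{proof}

\subsection{Triangular partitions of unity}

The next result is the analogue of Proposition \ref{prop:partition}.

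\begin{prop}\label{prop:partition_matrix}
Let $\rho_0 \in M_n$ be positive definite with $\tr \rho_0 = 1$. There exist a finite set $J \subset \bZ$ and upper triangular matrices $\alpha_j, \beta_j$ for $j \in J$ such that $\sum_j \alpha_j \beta_j = 1$ and
\[
 \|(\alpha_j)\|_r + \|(\beta_j)\|_c + \|(2^{-j} \rho_0^{1/2} \alpha_j)\|_r + \sum_j 4^j \|\beta_j\|_2^2 \le C.
\]
\end{prop}

\begin{proof}
For $\rho \ge 0$ and $j \in \bZ$, let $g_j = 1 + 16^{-j} \rho^2$. By Cholesky factorization, there are unique upper triangular matrices $\psi_j$ and $\psi_j'$ with positive diagonal such that
\[
 \psi_j \psi_j^* = (\psi_j')^* \psi_j' = g_j^{-1}.
\]
Then $\phi_j = \psi_j \psi_j'$ is an upper triangular contraction with positive diagonal. It depends continuously on $\rho$ and satisfies
\begin{equation}\label{eqn:phi_high}
 \|\rho \phi_j\| \le 4^j \qand \|\phi_j \rho\| \le 4^j.
\end{equation}
Moreover,
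\[
 \|1 - \phi_j\|_2^2 \le 2 \tr (1 - \phi_j) \le -2 \log \det \phi_j = 2 \tr \log g_j.
\]
Since $\sum_{j \in \bZ} 4^j \log(1 + 16^{-j} x^2) \lesssim x$ for $x \ge 0$, it follows that
\begin{equation}\label{eqn:phi_trace}
 \sum_{j \in \bZ} 4^j \|1 - \phi_j\|_2^2 \lesssim \tr \rho,
\end{equation}
and the series converges uniformly for $\rho$ in bounded sets. Hence, for a sufficiently small universal constant $c > 0$, the map
\[
 \rho \mapsto \rho_0 + c \sum_{j \in \bZ} 4^j \big( (1 - \phi_j)^* (1 - \phi_j) + (1 - \phi_j)(1 - \phi_j)^* \big)
\]
is a continuous self-map of $\{\rho \ge 0 : \tr \rho \le 2\}$. Let $\rho$ be a fixed point. Note that $\rho \ge \rho_0$.

Let $p_m$ be the spectral projection of $\rho$ for $[4^m, 4^{m+1})$, where $m \in \bZ$. Only finitely many of these are non-zero, and they sum to $1$. By \eqref{eqn:phi_high} and the fixed point equation,
\[
 \|p_m \phi_j\| + \|\phi_j p_m\| \lesssim 4^{j-m} \qand \|p_m (1 - \phi_j)\| + \|(1 - \phi_j) p_m\| \lesssim 2^{m-j}.
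\]
Therefore the matrices $b_j = \phi_{j+1} - \phi_j$ satisfy
\begin{equation}\label{eqn:localized}
 \|p_m b_j\| + \|b_j p_m\| \lesssim \min(2^{m-j}, 4^{j-m}).
\end{equation}
Furthermore, $\sum_j b_j = 1$ with absolute convergence, and $\sum_j 4^j \|b_j\|_2^2 \lesssim 1$ by \eqref{eqn:phi_trace}.

Suppose that a family $(x_j)$ satisfies $\|x_j p_m\| \le \eta(m-j)$ for some $\eta \in \ell^1(\bZ)$. Then $\|x_j \xi\| \le \sum_m \eta(m-j) \|p_m \xi\|$, so $\|(x_j)\|_c \le \|\eta\|_1$ by Young's inequality. The same holds for rows, with $p_m$ on the left. Hence \eqref{eqn:localized} implies that
\begin{equation}\label{eqn:b_bounds}
 \|(b_j)\|_c + \|(b_j)\|_r + \|(2^{-j} \rho^{1/2} b_j)\|_r \lesssim 1.
\end{equation}

It also follows from \eqref{eqn:localized} that $\|b_l b_j\| \le \sum_m \|b_l p_m\| \|p_m b_j\| \lesssim 2^{-|l-j|/2}$. Taking the geometric mean of this bound and the one given directly by \eqref{eqn:localized}, we get
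\[
 \|p_m b_l b_j p_{m'}\| \lesssim 2^{-|m-l|/2} \, 2^{-|l-j|/4} \, 2^{-|j-m'|/2}.
\]
Schur's test now shows that $\|\sum_{|l-j| > R} b_l b_j\| \lesssim 2^{-R/4}$. Fix a universal $R$ for which this norm is at most $\frac14$, and let $\alpha_j = \sum_{|l-j| \le R} b_l$. Then there is a finite set $J$ such that $S = \sum_{j \in J} \alpha_j b_j$ satisfies $\|1 - S\| \le \frac12$. Set $\beta_j = b_j S^{-1}$. These matrices are upper triangular, and $\sum_{j \in J} \alpha_j \beta_j = 1$. The required estimates follow from \eqref{eqn:b_bounds} and the bound for $\sum 4^j \|b_j\|_2^2$, because $\|S^{-1}\| \le 2$ and $\rho_0 \le \rho$.
\end{proof}

\subsection{Truncation in nest algebras}

\begin{thm}\label{thm:truncation_nest}
Nest algebras on separable Hilbert spaces and the algebra $H^\infty(\bD, B(\ell^2))$ have the truncation property with a universal constant.
\end{thm}

\begin{proof}
Suppose first that $\cA \subset M_n$. Let $a$ be a finite family in $\cA$ with $\|a\|_{rc} \le 1$, and let $\lambda > 0$. As in the proof of Theorem \ref{thm:truncation}, the minimax theorem and continuity reduce the problem to the following: given a positive definite $\rho_0$ of trace $1$, find $F$ with values in $\cA$ such that $\|F\|_\infty \lesssim \lambda$ and
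\begin{equation}\label{eqn:two_sided}
 \bE \|\rho_0^{1/2} (S_a - F)\|_2^2 + \bE \|(S_a - F) \rho_0^{1/2}\|_2^2 \lesssim \lambda^{-2}.
\end{equation}

Let $A$ be the row $(\alpha_j)$ and $B$ the column $(\beta_j)$ from Proposition \ref{prop:partition_matrix}, and let $\Delta = \operatorname{diag}(2^j)_{j \in J} \otimes I_n$. Then
\[
 A B = 1, \qquad \|A\| + \|B\| + \|\rho_0^{1/2} A \Delta^{-1}\| + \|\Delta B\|_2 \lesssim 1.
\]
Reflection in the anti-diagonal is an anti-automorphism of $M_n$ that preserves upper triangular matrices, positivity and the trace. Apply the proposition to the reflection of $\rho_0$, and reflect back. After enlarging $J$ and padding with zeros, this gives a row $A'$ and a column $B'$ of upper triangular matrices with
\[
 A' B' = 1, \qquad \|A'\| + \|B'\| + \|\Delta^{-1} B' \rho_0^{1/2}\| + \|A' \Delta\|_2 \lesssim 1.
\]

Let $x_i = B a_i A'$ and $X = \sum \omega_i x_i$, so that $S_a = A X B'$ and $\|x\|_{rc} \lesssim 1$. The $x_i$ belong to the algebra $M_J(\cA)$ of $J \times J$ matrices over $\cA$. This is a nest algebra for a suitable ordering of the product basis, and $\Delta$ is diagonal in that basis. For each $\omega$, let $G(\omega)$ be obtained from $X(\omega)$ by Lemma \ref{lem:diagonal}, and set $F = A G B'$. Then $F$ takes values in $\cA$, we have $\|F\|_\infty \lesssim \lambda$, and $S_a - F = A (X - G) B'$. By \eqref{eqn:fourth},
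\begin{align*}
 \bE \|(S_a - F) \rho_0^{1/2}\|_2^2 &\lesssim \bE \|(X - G) \Delta\|_2^2 \lesssim \lambda^{-2} \, \bE \|X^* X \Delta\|_2^2 \\
 &\lesssim \lambda^{-2} \sum_i \|B a_i A' \Delta\|_2^2 \lesssim \lambda^{-2} \|a\|_c^2 \|A' \Delta\|_2^2 \lesssim \lambda^{-2}.
\end{align*}
In the same way, using \eqref{eqn:fourth} for the adjoints, we obtain
\[
 \bE \|\rho_0^{1/2} (S_a - F)\|_2^2 \lesssim \lambda^{-2} \sum_i \|\Delta B a_i A'\|_2^2 \lesssim \lambda^{-2} \|a\|_r^2 \|\Delta B\|_2^2 \lesssim \lambda^{-2}.
\]
This proves \eqref{eqn:two_sided}.

Now let $\cA$ be any of the algebras in the statement. Then there are finite dimensional nest algebras $\cA_N$ and complete contractions $\Phi_N: \cA \to \cA_N$ and $\Psi_N: \cA_N \to \cA$ such that
\begin{equation}\label{eqn:semidiscrete}
 \Psi_N \Phi_N (a) \to a \quad \text{weak-$*$ for all } a \in \cA.
\end{equation}
For nest algebras, this is the semidiscreteness theorem of Paulsen, Power and Ward \cite{PPW88}. For $H^\infty(\bD,B(\ell^2))$, let $P_N$ be the projection onto the first $N$ coordinates of $\ell^2$, and take
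\[
 \Phi_N(a) = \big[ P_N \widehat{a}(l-j) P_N \big]_{j,l=1}^N, \qquad \Psi_N(X)(z) = \frac1N \sum_{j \le l} X_{jl} z^{l-j}.
\]
The first map is a compression of $M_a$, the second is a compression of $X$ for each $z \in \bT$, and $\Psi_N \Phi_N(a)$ is a compressed Fej\'er mean of $a$.

If $F_N$ is a truncation of $\Phi_N(S_a)$ in $\cA_N$ at height $\lambda$, then any weak-$*$ cluster point of $\Psi_N(F_N)$ is a truncation of $S_a$ in $\cA$, with the same constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nest_intro}]
By \eqref{eqn:semidiscrete}, bounded, separately weak-$*$ continuous bilinear forms on $\cA$ are approximable. So the first two assertions follow from Theorems \ref{thm:truncation_nest}, \ref{thm:cotype} and \ref{thm:GT}. The spaces $S_1/T_1$ and $L^1(\bT,S_1)/H^1_0(\bT,S_1)$ are the preduals of the algebra of upper triangular operators on $\ell^2$ and of $H^\infty(\bD,B(\ell^2))$, respectively. Hence they embed isometrically into the corresponding duals, and cotype passes to subspaces.
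\end{proof}

\end{document}
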